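# Fixed-point-free automorphisms bound the derived length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite group with a fixed-point-free automorphism of order $n$ has derived length bounded in terms of $n$ alone. This group analogue of Kreknin's 1963 theorem on Lie rings was previously known only for prime $n$ and for $n=4$. More generally, if the automorphism satisfies an identity given by a primitive polynomial, then the derived length is bounded in terms of the degree of that polynomial.

## 1. Introduction

Kreknin [11] proved that a Lie ring with a fixed-point-free automorphism of order $n$ is soluble of derived length at most $2^n$. Whether a similar bound holds for finite groups is a long-standing problem. Such a group is soluble (Rowley [16]) and has $n$-bounded Fitting height (Dade [3], Jabara [6]), so the problem concerns $p$-groups. The obstacle is that the associated Lie ring of a $p$-group need not have the same derived length as the group.

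A bound was known for prime $n$ (Higman [5], Kreknin–Kostrikin [12]) and for $n=4$ (Kovács [10]). All other cases are recorded as open in [8, Remark 1.4]. Shalev [17] obtained bounds involving the rank of the group.

Moens [15] proposed replacing the order of the automorphism by a polynomial identity. For his "good" polynomials he bounded the nilpotency class, outside finitely many primes. The polynomial $1+x+\dots+x^{n-1}$ is not good when $n$ is composite. For arbitrary primitive polynomials, Khukhro and Moens [9] bounded the Fitting height.

We bound the derived length in both settings, with no restriction on the primes.

**Theorem A.** *There is a function $f_0$ such that every finite group with a fixed-point-free automorphism $\varphi$ satisfying $\varphi^n=1$ has derived length at most $f_0(n)$.*

Following [9], say that $\varphi$ satisfies the *elementary abelian identity* $f\in\mathbb Z[x]$ if $f(\varphi)$ annihilates every characteristic elementary abelian section of $G$. This holds, for example, if $f=\sum a_ix^i$ and $g^{a_0}(g^{a_1})^{\varphi}\cdots(g^{a_d})^{\varphi^d}=1$ for all $g\in G$.

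**Theorem B.** *If a finite group has a fixed-point-free automorphism satisfying an elementary abelian identity $f$, where $f$ is primitive, then its derived length is bounded in terms of $\deg f$.*

**Corollary C.**

1. *A locally finite or locally nilpotent group with a fixed-point-free automorphism of order $n$ is soluble of $n$-bounded derived length.*
2. *A finite soluble group with a coprime automorphism of order $n$ having $m$ fixed points has derived length at most $(f_0(n)+1)(1+\log_2m)$.*

The classification of finite simple groups enters only through Rowley's solubility theorem. We do not compute $f_0$.

**Outline.** The main task is to bound the derived length of a $p$-group acting on a module in which a subgroup $A\le\langle\varphi\rangle$ has no fixed points. Section 3 shows that it is enough to obtain nilpotency bounds that are polynomial in the number of generators. Sections 4 and 5 use polynomial identities of rings to control groups preserving a pairing whose large permanents vanish. Sections 6 and 7 apply this to soluble Lie algebras of operators, by induction on $|A|$. Section 8 transfers the result to groups.

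The use of elements with abelian normal closure in Section 3 is familiar from the restricted Burnside problem. The counting in Section 5 is modelled on Latyshev's proof of Regev's theorem [13].

## 2. Conventions and quoted results

Fix $n$ and a cyclic group $F=\langle\varphi\rangle$ of order $n$. *Bounded* means bounded in terms of $n$. In particular, bounds never depend on $p$. Brackets denote commutators in groups and Lie brackets in rings.

### Groups

An *$F$-group* is a finite $p$-group $G$, for some prime $p\nmid n$, with a possibly unfaithful action of $F$ such that $C_G(F)=1$. Its $F$-invariant sections are again $F$-groups. In the semidirect product $GF$, every element $g\varphi$ is conjugate to $\varphi$, so $(g\varphi)^n=1$.

A subset $\Sigma\subseteq G$ is *invariant* if it is closed under conjugation by $GF$. Put $\delta_0(\Sigma)=\Sigma$ and $\delta_{j+1}(\Sigma)=\{[x,y]:x,y\in\delta_j(\Sigma)\}$. For invariant $\Sigma$, induction gives
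$$\langle\Sigma\rangle^{(j)}=\langle\delta_j(\Sigma)\rangle. \tag{1}$$
Let $\Sigma(r,m)$ be the set of left-normed commutators of weight $m$ in elements of $\Sigma$ with at most $r$ distinct entries. It is also invariant.

Let $A=\langle\alpha\rangle\le F$. For $g_1,\dots,g_r\in G$, we call
$$H=G\cap\langle A,\ A^{g_i\varphi^j}:1\le i\le r,\ 0\le j<n\rangle$$
an *$r$-parameter subgroup*. It is $F$-invariant. By the Schur–Zassenhaus theorem, $HA$ is generated by $t=nr+1$ conjugates $A^{h_1},\dots,A^{h_t}$ with $h_i\in H$. Since $HA$ is generated by $p'$-elements, $H=[H,A]$.

The invariant set
$$\Sigma_A=\{(\alpha^g)^{-1}\alpha^{g'}:g,g'\in G\}$$
generates $[G,A]$. Any $r$ of its elements lie in a $2r$-parameter subgroup.

### Modules

Let $\Lambda=\mathbb Z[1/n,\zeta]$, where $\zeta$ is a primitive $n$th root of unity. A *module* for an $F$-group $G$ is a right $\Lambda[GF]$-module of finite $p$-power order. It is a direct sum of eigenspaces for the characters of $A$.

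For a subgroup $B$ of order dividing $n$, put $e_B=|B|^{-1}\sum_{b\in B}b$. Put $\varepsilon=1-e_A$. We write $\Delta(N)$ for the augmentation ideal of $\Lambda N$, and for its image in any ring under consideration. Recall that $\Delta(\gamma_j(N))\subseteq\Delta(N)^j$.

### Quoted results

Besides standard facts on coprime action and the Lazard and Mal'cev correspondences [7], we use the following.

**(K)** A Lie ring with a fixed-point-free automorphism of order dividing $n$ has derived length at most $k:=2^n$ [11]. This applies to the associated Lie ring $L(G)=\bigoplus\gamma_i(G)/\gamma_{i+1}(G)$ of an $F$-group.

**(S)** A Lie ring graded by a finite cyclic group, with trivial zero component and at most $d$ nonzero components, has derived length at most $2^d$ [17].

**(W)** A connected linear algebraic group with an automorphism having finitely many fixed points is soluble [18, 19].

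**(PI)** Call a ring PI if it satisfies a multilinear identity over $\mathbb Z$ with some coefficient $\pm1$.

- Matrix rings over a PI ring are PI.
- A prime PI ring embeds, as a spanning subring, in a matrix algebra over an algebraically closed field.
- The $m\times m$ matrices over a field satisfy no identity of degree less than $2m$.
- The prime radical of a finitely generated PI algebra over a commutative Noetherian ring is nilpotent.

For the first three statements see [14, Chapter 13]. The last is the Razmyslov–Kemer–Braun theorem [2].

**(BK)** Suppose that a ring without unit is generated by $\ell$ elements and satisfies a multilinear identity of degree $c$ with some coefficient $\pm1$. Suppose that every word of length at most $c$ in the generators has $\kappa$th power zero. Then the ring is nilpotent of index at most $C(c,\kappa)\ell$. This follows immediately from the bound of Belov and Kharitonov [1] in Shirshov's height theorem, which is linear in $\ell$.

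## 3. Slow growth of the nilpotency class

**Lemma 3.1.** *There is an integer $s=s(n)$ with the following property. Call a pair of positive integers $(r,m)$ admissible if $m<2^{\lfloor(r-1)/s\rfloor}$. Let $(r,m)$ be admissible and let $\Sigma$ be an invariant subset of an $F$-group $G$.*

1. *If any $r$ elements of $\Sigma$ generate a subgroup of class at most $m$, then $\langle\Sigma\rangle$ has derived length at most $srm$.*
2. *In all cases, $\langle\Sigma\rangle/\langle\Sigma(r,m)\rangle$ has derived length at most $srm$.*

If $m(r)$ is bounded by a polynomial in $r$, then $(r,m(r))$ is admissible for all large $r$.

*Proof.* By (K), every $F$-group $P$ satisfies $P^{(k)}\le\gamma_{2^k+1}(P)$. Iterating gives $P^{(jk)}\le\gamma_{(2^k+1)^j}(P)$. Choose $j$ with $(2^k+1)^j>n2^{jk}$, and put $b=jk$, $l=n2^b$ and $s=2l$. Then
$$P^{(b)}\le\gamma_{l+1}(P)\qquad\text{for every $F$-group }P. \tag{2}$$

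Part 2 follows from part 1 applied to $G/\langle\Sigma(r,m)\rangle$. To prove part 1, assume $\langle\Sigma\rangle\ne1$. Let $c_i$ be the largest class of a subgroup generated by $i$ elements of $\Sigma$. By admissibility, $c_{i+s}<2c_i$ for some $i\le r-s$. Put $U=\Sigma(i,c_i)$.

Every element of $U$ lies in a subgroup generated by two elements of $\Sigma$, because $[v,x]=(x^v)^{-1}x$. Take $u_1,\dots,u_l\in U$ and fix one of them, $u$. The $i$ entries of $u$, together with $2l$ further elements of $\Sigma$, generate a subgroup $Q$ containing $u_1,\dots,u_l$. We have $u\in\gamma_{c_i}(Q)$, and this subgroup is abelian because $c_{i+s}<2c_i$.

Thus each generator of $\langle u_1,\dots,u_l\rangle$ has abelian normal closure in that group. By Fitting's theorem the group has class at most $l$.

In particular, any $2^b$ elements of $U$ lie in an $F$-invariant subgroup of class at most $l$. By (1) and (2), $\langle U\rangle^{(b)}=1$. On passing to $G/\langle U\rangle$, the number $c_i$ decreases and no other $c_j$ increases. Since $c_1+\dots+c_r\le rm$, the process ends after at most $rm$ steps. ∎

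## 4. Modules with a polynomial identity

**Proposition 4.1.** *Let $f\ne0$ be a multilinear polynomial of degree $c$ with coefficients in $\{0,\pm1\}$. Let $G=[G,A]$ be an $F$-group, let $X$ be a module, and let $R$ be the image of $\Lambda[GA]$ in $\operatorname{End}X$. If $\varepsilon R\varepsilon$ satisfies $f$, then $G^{(d)}$ acts trivially on $X$ for some $d=d(n,f)$.*

For an $r$-parameter subgroup $H$, let $R_H$ be the image of $\Lambda[HA]$ in $R$.

**Lemma 4.2.** *In this situation put $\nu=c(nr+1)$. The ideal $\Delta(\gamma_\nu(H)')R_H$ of $R_H$ is nilpotent of index bounded in terms of $n,f,r$.*

*Proof.* **An identity for $R_H$.** The image of $\Delta(HA)$ is $\mathcal I=\sum_{i\le t}h_i^{-1}\varepsilon R_H$. Let $u$ be the row $(h_1^{-1}\varepsilon,\dots,h_t^{-1}\varepsilon)$. Any $a_j\in\mathcal I$ can be written as $uv_j$, with $v_j$ a column over $\varepsilon R_H$. Then
$$a_1\cdots a_m\,u=u\,(v_1u)\cdots(v_mu),\qquad v_ju\in M_t(\varepsilon R\varepsilon).$$
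By (PI), $M_t(\varepsilon R\varepsilon)$ satisfies a multilinear identity $g$ depending only on $f$ and $t$. Hence $g(\mathcal I,\dots,\mathcal I)\mathcal I=0$. Since $\mathcal I$ contains all Lie brackets of $R_H$, the ring $R_H$ is PI, with an identity depending only on $f$ and $t$.

**A universal ring.** Let $\tilde G$ be the group with $F$-action generated by the orbits of $x_1,\dots,x_r$, subject to $(g\varphi)^n=1$ for all $g\in\tilde G$. Define $\tilde H\le\tilde G$ from $x_1,\dots,x_r$ by the formula for a parameter subgroup. The group $\Gamma=\tilde HA$ is generated by $t$ conjugates $A_i$ of $A$.

Each instance of the lemma with the given $n,A,f,r$ gives surjections $\tilde H\to H$ and $\Lambda\Gamma\to R_H$. Let $\tilde R$ be the quotient of $\Lambda\Gamma$ by the intersection of the kernels of all the latter maps. It is a finitely generated PI algebra, so its prime radical is nilpotent. With $\varepsilon_i=1-e_{A_i}$, each ring $\varepsilon_i\tilde R\varepsilon_i$ satisfies $f$.

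Every prime quotient of $\tilde R$ embeds in and spans some $\operatorname{End}W$, where $W$ is finite-dimensional over an algebraically closed field. The identity $f$ gives $\dim W\varepsilon_i\le c$. The subspace $\sum W\varepsilon_i=[W,\Gamma]$ is $\Gamma$-invariant, so it is $0$ or $W$. In either case $\dim W\le ct=\nu$.

The representations of $\Gamma$ of degree $\nu$ over commutative $\Lambda$-algebras are parametrized by a finitely generated commutative $\Lambda$-algebra. Its finitely many minimal primes give representations $\rho_1,\dots,\rho_q$ over algebraically closed fields. An element of $\Lambda\Gamma$ killed by all $\rho_j$ is killed by every representation of degree at most $\nu$ over a field. Its image therefore lies in the prime radical of $\tilde R$.

**The groups $\rho_j(\tilde H)$.** Induce $\rho_j|_{\tilde H}$ to $\tilde HF$, and let $\mathbf H$ be the Zariski closure of the image of $\tilde H$. The equation $(x\varphi)^n=1$ holds on $\mathbf H$, so $C_{\mathbf H}(\varphi)$ has exponent dividing $n$. As $n$ is invertible in the field, this linear group is finite by Burnside's theorem. By (W), $\mathbf H^\circ$ is soluble. By the Lie–Kolchin theorem, $\tilde H$ has a normal subgroup $\tilde T$ of finite index that is triangularizable in every $\rho_j$.

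Given $H$, shrink $\tilde T$ so that it lies in the kernel of $\tilde H\to H$. Let $\tilde P/\tilde T$ be a Sylow $p$-subgroup of $\tilde H/\tilde T$. Then $\tilde P$ maps onto $H$.

Let $W$ be a composition factor of $\rho_j|_{\tilde P}$. By Clifford's theorem, $W$ is induced from a weight space of $\tilde T$. The stabilizer acts on that space as an irreducible nilpotent group, hence monomially. So $W$ is a direct sum of lines that are permuted by $\tilde P$ and stabilized by $\tilde T$. The resulting permutation group is a $p$-group of degree at most $\nu$. It embeds in the unitriangular group of degree $\nu$ over $\mathbb F_p$, so its class is less than $\nu$. Hence $\gamma_\nu(\tilde P)'$ acts trivially on $W$.

It follows that every $\rho_j$ kills $\Delta(\gamma_\nu(\tilde P)')^\nu$. This set thus maps into the prime radical of $\tilde R$, whose nilpotency index depends only on $n,A,f,r$. Now pass to $R_H$ and use that $\gamma_\nu(H)'$ is normal in $HA$. ∎

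*Proof of Proposition 4.1.* We may assume that $G$ acts faithfully. Choose $r=r(n,c)$ so that $(r,m)$ is admissible, where $m=c(12cnr+1)$. Put $\Sigma_1=\Sigma_A(r,m)$ and $\Sigma_2=\delta_1(\Sigma_1)$. By Lemma 3.1(2), it suffices to bound the derived length of $\langle\Sigma_2\rangle=\langle\Sigma_1\rangle'$.

Take $z_1,\dots,z_l\in\Sigma_2$. Each $z_i$ lies in $\gamma_m(H_i)'$ for a $4r$-parameter subgroup $H_i$. As in the proof of Lemma 4.2, we can write
$$z_i-1=\sum_{j\le4nr+1}h_{ij}^{-1}\varepsilon u_{ij},\qquad h_{ij}\in H_i,\quad u_{ij}\in R_{H_i}. \tag{3}$$
Let $\mathcal Y\subseteq\varepsilon R\varepsilon$ consist of all the elements $\varepsilon u_{ij}(z_{i'}-1)h_{i''j''}^{-1}\varepsilon$. Then $|\mathcal Y|\le(4nr+1)^2l^3$.

A word of length at most $c$ in $\mathcal Y$ involves at most $3c$ of the subgroups $H_i$. It therefore lies in $\Delta(\gamma_m(H)')R_H$ for a $12cr$-parameter subgroup $H$. By Lemma 4.2 it is nilpotent of $(n,f)$-bounded index. By (BK), $\mathcal Y^q=0$ for some $q\le C(n,f)l^3$.

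In a product of $2q+1$ factors $z_i-1$, expand the odd-numbered factors by (3). Every resulting term contains a product of $q$ elements of $\mathcal Y$, so it vanishes. Hence $\langle z_1,\dots,z_l\rangle$ has class at most $2C(n,f)l^3$. Lemma 3.1(1), with $l$ large in terms of $n$ and $f$, completes the proof. ∎

## 5. Pairings with vanishing permanents

**Proposition 5.1.** *Let $G=[G,A]$ be an $F$-group and let $X,Y$ be modules. Let $E$ be a commutative $\Lambda$-algebra on which $GF$ acts, with $GA$ acting trivially. Let $\beta:X\times Y\to E$ be bilinear and $GF$-equivariant. Suppose that*
$$\operatorname{per}\big(\beta(x_i,y_j)\big)_{i,j\le T}=0\qquad\text{for all }x_i\in X\varepsilon,\ y_j\in Y.$$
*Then there are $d,c$, depending only on $n,T$, such that $\beta(X,Y\Delta(G^{(d)}))$ generates an ideal whose $c$th power is zero.*

*Proof.* We may assume $T\ge2$. Let $*$ be the anti-automorphism of $\Lambda[GA]$ that inverts group elements. Then $\beta(xa,y)=\beta(x,ya^*)$. Put $\mathcal E=\varepsilon\Lambda[GA]\varepsilon$. Let $P_q$ be the ideal generated by the $q\times q$ permanents with row entries in $X\varepsilon$ and column entries in $Y$. Thus $P_T=0$.

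**Claim.** *For each $q\ge1$ there is a nonzero multilinear polynomial $f_q$, depending only on $q$ and with coefficients in $\{0,\pm1\}$, such that, with $m=\deg f_q$,*
$$\beta(Xf_q(\mathcal E),Y)\,P_q^{\,m-1}\subseteq P_{q+1}.$$

Work modulo $P_{q+1}$. Let $\pi$ be the permanent with row entries $x_1,\dots,x_q$ and column entries $y_1,\dots,y_q$. Let $\pi_{ij}$ be the permanent obtained by deleting row $i$ and column $j$. For $x\in X\varepsilon$ and $a,b\in\mathcal E$, adjoin the row $xa$ and the column $yb^*$. Expanding gives
$$\beta(xab,y)\,\pi=-\sum_{i,j}\beta(xa,y_j)\,\beta(x_ib,y)\,\pi_{ij}. \tag{4}$$

Take $a_1,\dots,a_m\in\mathcal E$ and $m-1$ such permanents $\pi_1,\dots,\pi_{m-1}$. Put $M=1+q(m-1)$. List $x$ and all row entries as $u_1,\dots,u_M$, and list $y$ and all column entries as $v_1,\dots,v_M$. Put $a_l=\varepsilon$ for $l>m$. For $\sigma,\tau\in S_M$ define
$$\mu(\sigma,\tau)=\prod_{l=1}^M\beta(u_{\sigma(l)}a_l,\ v_{\tau(l)}).$$
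For each $\rho\in S_m$, applying (4) $m-1$ times expresses
$$w_\rho=\beta(xa_{\rho(1)}\cdots a_{\rho(m)},y)\,\pi_1\cdots\pi_{m-1}$$
as a signed sum of at most $((q+1)!)^m$ terms $\mu(\sigma,\tau)$.

If we sum $\mu(\sigma,\tau)$ over all rearrangements of the values of $\sigma$ in $q+1$ fixed positions, the result is a multiple of a permanent of size $q+1$, hence zero. The same holds for $\tau$. So a term in which $\sigma$ or $\tau$ has a decreasing subsequence of length $q+1$ is minus a sum of fewer than $(q+1)!$ terms with fewer inversions.

Call $(\sigma,\tau)$ reduced if neither permutation has such a subsequence. A permutation without one is a union of $q$ increasing subsequences, and so is determined by a $q$-colouring of its positions and one of its values. There are therefore at most $q^{4M}$ reduced pairs.

We have now expressed each $w_\rho$ as an integer combination of reduced terms. The coefficient vector depends only on $q,m,\rho$, and its entries have absolute value at most $((q+1)!)^{m+M^2}$. For fixed $q$, the $2^{m!}$ subset sums of these vectors take at most $\exp(O(m^2q^{4qm}))$ values. For large $m$, two different subsets have the same sum. Their difference gives $f_q$ and proves the claim.

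Let $f=f_1\cdots f_{T-1}$, in disjoint sets of variables, and let $\mathfrak b$ be the ideal generated by $\beta(Xf(\mathcal E),Y)$. The factors before $f_q$ can be absorbed into $X$, and those after it can be moved to $Y$. Hence $\mathfrak bP_q^{\deg f_q-1}\subseteq P_{q+1}$ for all $q<T$. Also $\mathfrak b\subseteq P_1$. So $\mathfrak b$ is nilpotent of index bounded in terms of $T$.

The ideal $\mathfrak b$ is $GF$-invariant, so $X_0=\{x:\beta(x,Y)\subseteq\mathfrak b\}$ is a submodule. Proposition 4.1 applies to $X/X_0$ and gives $X\Delta(G^{(d)})\subseteq X_0$. Moving $\Delta(G^{(d)})$ across $\beta$ finishes the proof. ∎

## 6. The induction, and commutative subalgebras

We prove Theorem A for $F$-groups by induction on $n$. The case $n=1$ is trivial. For fixed $n$, we prove the following statement for $A\le F$ by induction on $|A|$.

> **M($A$).** There is a bounded $d$ such that, for every $F$-group $G$, the subgroup $G^{(d)}$ acts trivially on every module $V$ with $C_V(A)=0$.

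This is trivial for $A=1$. In Sections 6–8 we assume that $A\ne1$ and that M($B$) holds, with a common bound $d_0$, for every proper subgroup $B<A$. For any module $V$, the quotient of $V$ by the submodule $\sum_{g\in G}Ve_{B^g}$ has no nonzero $B$-fixed points. Therefore
$$V\Delta(G^{(d_0)})\subseteq\sum_{g\in G}Ve_{B^g}\qquad(B<A). \tag{5}$$

A *$G$-ring* is a $\Lambda$-algebra $R$ of finite $p$-power order, with a homomorphism $GF\to R^\times$ under which $e_A$ becomes $0$. The group $GF$ acts on $R$ by conjugation, and "invariant" refers to this action. Let $e_\eta$ be the idempotent of a character $\eta$ of $A$. If $x$ lies in the eigenspace $R_\chi$, then
$$e_\eta x=xe_{\eta\chi}. \tag{6}$$
In particular, $e_\eta x=0$ when $\eta\chi=1$.

Let $E$ be an invariant commutative subalgebra of $R$. For $g\in GF$, let $J(g)$ be the ideal of $E$ generated by all $b^g-b$ with $b\in E$. For a subgroup $Q$ and a subset $Z$, put
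$$J(Q)=\sum_{g\in Q}J(g),\qquad J[Z]=\prod_{z\in Z}J(z).$$
For any ideal $\mathfrak c$, the set $\{g:J(g)\subseteq\mathfrak c\}$ is a subgroup. So in the definition of $J(Q)$ it suffices to sum over generators of $Q$.

**Lemma 6.1.** *Let $Z_0,\dots,Z_l$ be nonempty subsets of $GA$. Suppose that every subgroup disjoint from $Z_0$ is disjoint from some $Z_i$ with $i\ge1$. Then*
$$J[Z_0]^{|Z_1|\cdots|Z_l|}\subseteq J[Z_1]+\dots+J[Z_l].$$

*Proof.* For each tuple $(z_i)\in Z_1\times\dots\times Z_l$, the subgroup $\langle z_1,\dots,z_l\rangle$ meets $Z_0$. Hence $J[Z_0]\subseteq\sum_iJ(z_i)$. Multiply these inclusions over all tuples and expand. Each term selects one pair $(i,z_i)$ from each tuple. For some $i$ it selects $(i,z)$ for every $z\in Z_i$, since otherwise there would be a tuple with no selected pair. That term lies in $J[Z_i]$. ∎

**Lemma 6.2.** *Let $1\ne B\le A$ and $g\in G$. There are an element $h\in G$ with $B^h=B^g$ and a set $\Omega\subseteq G$ of bounded size with the following property. If $Q\le GA$ satisfies $Q\cap A\le B$ and $h\notin Q$, then $Q\cap A^\omega\le B_0^{\,\omega}$ for some $\omega\in\Omega$ and some proper subgroup $B_0<B$.*

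*Proof.* Put $P=G\cap\langle B,\ B^{ga}:a\in A\rangle$. This group is $A$-invariant, has a bounded number of generators, and satisfies $P=[P,B]$. By Schur–Zassenhaus, $B^g=B^h$ for some $h\in P$.

Decompose $P/\Phi(P)$ into irreducible $\mathbb F_pA$-modules. For each summand choose a minimal $A$-invariant subgroup $S$ mapping onto it. By Maschke's theorem, $\bar S=S/\Phi(S)$ is isomorphic to that summand. Thus $S$ has at most $n$ generators, and $B$ acts nontrivially on it. Let $\Omega$ consist of $1$ and such generators for all the chosen subgroups $S$.

These subgroups generate $P$. As $h\notin Q$, one of them, $S$, is not contained in $Q$. The image $W$ of $S\cap Q$ in $\bar S$ is then a proper subspace. Choose a generator $\omega\in\Omega\cap S$ with $\bar\omega\notin W$, and put $C=C_A(S)=C_A(\bar S)$.

Suppose that $a,b^\omega\in Q$ for some $a,b\in A\setminus C$. Then $a-1$ and $b-1$ preserve $W$, and they are invertible on $\bar S$ by Schur's lemma. The image of $[b^\omega,a]\in S\cap Q$ is $\bar\omega(1-b)(a-1)$. This forces $\bar\omega\in W$, a contradiction.

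Hence one of $Q\cap A$ and $Q\cap A^\omega$ lies in $C=C^\omega$. It then lies in $Q\cap C\le B\cap C$. The subgroup $B_0=B\cap C$ is proper in $B$ and is centralized by $\omega$. ∎

**Proposition 6.3.** *There are bounded $a,d$ such that, for every invariant commutative subalgebra $E$ of a $G$-ring $R$,*
$$\Delta(G^{(d)})\,J(A)^a=J(A)^a\,\Delta(G^{(d)})=0.$$

*Proof.* The opposite ring is a $G$-ring via inversion, so it suffices to treat the first product. For $B<A$ put $\mathfrak q_B=J[A\setminus B]$. We first show that
$$e_B\,\mathfrak q_B^{\,n^2}=0. \tag{7}$$

For $z\in A$, the ideal $J(z)$ is generated by the eigenspaces $E_\chi$ with $\chi(z)\ne1$. So $\mathfrak q_B^{n^2}$ is generated by products of eigenvectors in which, for each $z\in A\setminus B$, some character $\chi_z$ with $\chi_z(z)\neq1$ occurs at least $n$ times. The common kernel of the $\chi_z$ lies in $B$. Hence, for each character $\eta$ trivial on $B$, some subproduct has character $\eta^{-1}$. Since $e_B$ is the sum of these $e_\eta$, equation (6) gives (7).

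List the proper subgroups of $A$ as $B_1,\dots,B_l$, in nondecreasing order of size. Put $N=G^{(d_0)}$, $V_0=R$ and $V_i=V_{i-1}\Delta(N)E$. The $V_i$ form a descending chain, and each is closed under right multiplication by $E$ and $GF$. We show by induction that a bounded power of $\mathfrak q_{B_i}$ annihilates $V_i$.

For $B_1=1$ this is (7). Let $i>1$, $B=B_i$ and $V=V_{i-1}$. Given $g\in G$, take $h$ and $\Omega$ from Lemma 6.2. Apply Lemma 6.1 to
$$Z_0=(A\setminus B)\cup\{h\}$$
and the sets $(A\setminus B_0)^\omega$, for $B_0<B$ and $\omega\in\Omega$. By induction, a bounded power of each conjugate of $\mathfrak q_{B_0}$ annihilates $V$. Hence so does a bounded power of $\mathfrak q_BJ(h)$. Moreover,
$$\mathfrak q_B^2\subseteq h^{-1}\mathfrak q_Bh+\mathfrak q_BJ(h).$$
Together with the conjugate of (7) by $h$, this shows that a bounded power of $\mathfrak q_B$ annihilates $Ve_{B^g}$. The bound does not depend on $g$. By (5), that power annihilates $V_i$.

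Finally, Lemma 6.1 with $Z_0=\{\alpha\}$ and $Z_i=A\setminus B_i$ puts a bounded power of $J(A)$ inside $\sum_i\mathfrak q_{B_i}$. So a bounded power of $J(A)$ annihilates $V_l$. The result follows because $V_l\supseteq\Delta(N)^l\supseteq\Delta(N^{(l)})$. ∎

## 7. Soluble Lie subalgebras

In this section $H$ is an $r$-parameter subgroup and $t=nr+1$. A quantity is *polynomial* if it is bounded by a polynomial in $r$ that depends only on $n$. A *deep* subgroup is a term $H^{(d)}$ of the derived series with $d$ bounded, independently of $r$.

For an invariant $\Lambda$-submodule $M$ of an $H$-ring, let $D_N(M)$ be the span of all $y^w-y$ with $y\in M$ and $w\in N$. Then $D_{N'}(M)\subseteq D_N(D_N(M))$.

**Proposition 7.1.** *Let $L$ be an invariant Lie $\Lambda$-subalgebra of an $H$-ring $R$, of derived length at most $k$. There are a deep subgroup $N$ and a polynomial $c$ such that the associative power $D_N(L)^c$ is zero.*

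We begin with two observations. Let $E$ be an invariant commutative subalgebra, and put $I=J(A)$ and $J=J(HA)=\sum_{i\le t}h_i^{-1}Ih_i$. Proposition 6.3 and its conjugates give a bounded $a$ and a deep $N\le H^{(d_0)}$ such that
$$\Delta(N)I^a=I^a\Delta(N)=0,\qquad \Delta(N)J^{at}=0. \tag{8}$$
Also, $y^w-y=w^{-1}[y,w-1]=[w^{-1}-1,y]w$. Hence
$$D_N(M)\subseteq R\Delta(N)+R\Delta(N)M,\qquad D_N(M)\subseteq\Delta(N)R+M\Delta(N)R. \tag{9}$$

A *reduction* of $(R,L)$ consists of two steps.

- Replace $L$ by an invariant Lie subalgebra $L_1$ containing $D_{N_1}(L)$ for some deep $N_1$, and replace $R$ by the algebra $R_1$ generated by $L_1$ and $HF$.
- Factor out an ideal of $R_1$ that is nilpotent of polynomial index.

If the conclusion of Proposition 7.1 holds after a reduction, with deep subgroup $N_2$, then it holds before the reduction with $(N_1\cap N_2)'$. We may therefore make a bounded number of reductions.

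**Lemma 7.2.** *Let $X$ be an invariant abelian ideal of $L$. There is a reduction with $X\subseteq L_1$ after which $X$ is central in the Lie algebra and is fixed pointwise by a deep subgroup.*

*Proof.* Let $E$ be the unital algebra generated by $X$, and take $I,J,N$ as in (8). Put $Y=D_N(L)$. The algebra $L$ acts on $E$ by derivations. So for every ideal $\mathfrak c$ of $E$ we have $L\mathfrak c^{j+1}\subseteq\mathfrak c^jR$ and $\mathfrak c^{j+1}L\subseteq R\mathfrak c^j$. By (8) and (9),
$$YI^{a+1}=I^{a+1}Y=0,\qquad YJ^{at+1}=0. \tag{10}$$

Consider the pairing $E\times Y\to E/J$ given by the Lie bracket. Put $T=a+1$, and take $x_1,\dots,x_T\in D_A(E)\subseteq I$ and $y_1,\dots,y_T\in Y$. By (10),
$$[\dots[[x_1\cdots x_T,y_1],y_2],\dots,y_T]=0.$$
Expand by the Leibniz rule. Every term in which some $x_i$ is not differentiated lies in $J$. The remaining terms sum to $\operatorname{per}([x_i,y_j])$, which therefore lies in $J$.

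Proposition 5.1 gives a deep $N_0\le N$ such that $[E,D_{N_0}(Y)]$ generates an ideal that is nilpotent of bounded index modulo $J$. Put $N_1=N_0'$, so that $D_{N_1}(L)\subseteq D_{N_0}(Y)$. Let $\mathfrak b$ be the ideal of $E$ generated by $[E,D_{N_1}(L)]$ and $D_N(E)$. A bounded power of $\mathfrak b$ lies in $J$, and $\mathfrak bJ^{at+1}=0$ by (8)–(10). So $\mathfrak b$ is nilpotent of polynomial index.

Put $L_1=\{y\in L:[E,y]\subseteq\mathfrak b\}$. This invariant Lie subalgebra contains $X$ and $D_{N_1}(L)$. We have $\mathfrak bR_1=R_1\mathfrak b$, and factoring out this ideal gives the required reduction. ∎

**Lemma 7.3.** *Let $X$ be an invariant ideal of $L$ such that $[X,X]$ is central in $L$. There is a reduction with $L_1=L$ after which $[X,D_{N_1}(X)]=0$ for some deep $N_1$.*

*Proof.* We may assume that $R$ is generated by $L$ and $HF$. Let $E$ be the unital algebra generated by $[X,X]$, take $J,N$ as in (8), and put $Y=D_N(X)$. Since $E$ commutes with $L$, every invariant ideal $\mathfrak c$ of $E$ satisfies $R\mathfrak c=\mathfrak cR$.

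Work first in $\bar R=R/RJ$. The image $\bar E$ of $E$ commutes with $HA$. In particular, $[X_\chi,X_\eta]$ vanishes in $\bar E$ unless $\eta=\chi^{-1}$.

Let $\chi\ne1$ and $B=\ker\chi$. Take $x_1,\dots,x_n\in X_\chi$ and $y_1,\dots,y_n\in X_{\chi^{-1}}$, and put $\pi=\operatorname{per}([x_i,y_j])$. The characters trivial on $B$ are the powers of $\chi$, so (6) gives $e_Bx_1\cdots x_n=0$. Each $y_j$ commutes with $e_B$. Bracketing successively with $y_1,\dots,y_n$ gives $e_B\pi=0$.

Since $\pi$ commutes with $H$ in $\bar R$, we have $e_{B^h}\pi=0$ there for every $h\in H$. By (5), $\Delta(N)\pi=0$. By (9), $Y\pi=0$, and hence
$$[X,Y]\,\pi=0\quad\text{in }\bar R. \tag{11}$$

Now consider the bracket pairing $X\times Y\to\bar E$. Take a permanent of size $n^2$ whose row and column entries are eigenvectors, with nontrivial characters in the rows. It is zero or a product of permanents of square blocks, one for each nontrivial character. Some block has size greater than $n$, and its permanent vanishes by Laplace expansion and (11). By multilinearity, Proposition 5.1 applies with $T=n^2$.

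As in Lemma 7.2, we obtain a deep $N_1\le N$ such that the ideal $\mathfrak b$ of $E$ generated by $[X,D_{N_1}(X)]$ has a bounded power inside $RJ$. By (8) and (9), $\mathfrak bJ^{at}=0$ in $R$. So $R\mathfrak b$ is nilpotent of polynomial index, and we factor it out. ∎

*Proof of Proposition 7.1.* We use induction on $j$, where $L^{(j)}=0$. For $j=1$, apply Lemma 7.2 with $X=L$. For $j\ge2$, make the following four reductions, keeping the same names for the successive algebras.

1. By Lemma 7.2, make $L^{(j-1)}$ central.
2. Put $X=L^{(j-2)}$. By Lemma 7.3, arrange that $D_N(X)\subseteq Z(X)$ for a deep $N$.
3. Apply Lemma 7.2 to the abelian ideal $Z(X)$, and let $X_1$ be the image of $X\cap L_1$. It is an ideal of the new $L$ and contains $L^{(j-2)}$. For a deep $N$ we have $D_N(D_N(X_1))=0$, so $N'$ fixes $X_1$ pointwise.
4. For $x\in X_1$, $y\in L$ and $w\in N'$, we now have $[x,y^w]=[x,y]^w=[x,y]$. So $D_{N'}(L)\subseteq C_L(X_1)$, and we replace $L$ by $C_L(X_1)$.

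After these steps $L^{(j-2)}\subseteq X_1$ is central in $L$, so $L^{(j-1)}=0$. The induction hypothesis applies. ∎

## 8. Proof of Theorem A

**Proposition 8.1.** *Let $H$ be an $r$-parameter subgroup and $R$ an $H$-ring. There are a deep subgroup $N$ and a polynomial $m$ such that $\Delta(\gamma_m(N))^m=0$ in $R$.*

*Proof.* We may assume that $R$ is spanned by $HF$. Take $c$ from Proposition 7.1, and take $N$ deep enough for both that proposition and (8).

Let $K$ be an $F$-invariant normal subgroup of $H$. The ideal $\mathcal K=\Delta(K)R$ is nilpotent, since $K$ and $R$ have $p$-power order. Let $\ell(K)$ be its nilpotency index.

**Commutation with $N$ shrinks $\ell$.** The graded ring $\bigoplus_i\mathcal K^i/\mathcal K^{i+1}$ is an $H$-ring. Let $L$ be its Lie subalgebra generated by the elements $g-1+\mathcal K^2$ for $g\in K$. This is a homomorphic image of $L(K)\otimes\Lambda$, so it has derived length at most $k$ by (K). By Proposition 7.1, $D_N(L)^c=0$.

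For $g\in K$ and $w\in N$ we have
$$[g,w]-1\equiv(g-1)^w-(g-1)\pmod{\mathcal K^2}.$$
As $D_N(L)$ is invariant, it follows that $(\Delta([K,N])R)^c\subseteq\mathcal K^{c+1}$. With $\theta=c/(c+1)$, this gives
$$\ell([K,N])\le c\left\lceil\frac{\ell(K)}{c+1}\right\rceil\le\theta\,\ell(K)+c.$$
Iterate this inequality, and use that $[K,\gamma_j(N)]\le[K,N,\dots,N]$ with $j$ copies of $N$. We obtain
$$\ell([K,\gamma_j(N)])\le\theta^j\ell(K)+c(c+1). \tag{12}$$

**An inequality in the other direction.** Choose a polynomial $j$ with $\theta^j\le\frac1{2(at+1)}$, and put $K=[\gamma_j(N),HA]$. Since $HA$ is generated by conjugates of $A$, coprime action gives $K=[K,HA]$.

In the $H$-ring $R/\Delta(K')R$, the group $K$ spans an invariant commutative algebra $E$. The equality $K=[K,HA]$ gives $\Delta(K)\subseteq J(HA)$ in $E$. Since $K\le N$, equation (8) shows that $\Delta(K)^{at+1}=0$ in this quotient. Hence
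$$\ell(K)\le(at+1)\,\ell(K'). \tag{13}$$

But $K'\le[K,\gamma_j(N)]$. Combining (12) and (13) gives
$$\ell(K)\le\tfrac12\ell(K)+(at+1)c(c+1).$$
So $\ell(K)$ is polynomial. As $\gamma_{j+1}(N)\le K$, the proposition follows. ∎

**Proof of M($A$).** We may assume that $G$ acts faithfully on $V$. The group $F/A$ acts fixed-point-freely on $G/[G,A]$, so this quotient has bounded derived length by induction on $n$. It remains to treat $[G,A]=\langle\Sigma_A\rangle$.

By Proposition 8.1, there are a bounded $d$ and a polynomial function $m(\cdot)$ such that $\gamma_{m(r)}(H^{(d)})$ has class at most $m(r)$ for every $r$-parameter subgroup $H$. Choose a bounded $r$ so that $(r,m_0)$ is admissible, where $m_0=m(2^{d+1}r^2)$. Put
$$\Sigma_1=\delta_d(\Sigma_A),\qquad\Sigma_2=\Sigma_1(r,m_0).$$
By (1), $\langle\Sigma_1\rangle=[G,A]^{(d)}$. By Lemma 3.1(2), $\langle\Sigma_1\rangle/\langle\Sigma_2\rangle$ has bounded derived length.

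Any $r$ elements of $\Sigma_2$ involve at most $r^2$ elements of $\Sigma_1$. They therefore lie in $\gamma_{m_0}(H^{(d)})$ for a $2^{d+1}r^2$-parameter subgroup $H$, and so generate a group of class at most $m_0$. By Lemma 3.1(1), $\langle\Sigma_2\rangle$ has bounded derived length. This proves M($A$) and completes the induction on $|A|$. ∎

**Theorem A for $F$-groups.** Let $d$ be given by M($F$), and put $N=G^{(d)}$. The module $(N'/N'')\otimes\Lambda$ has no nonzero $F$-fixed points, so $N$ acts trivially on it. Thus $\gamma_3(N)\le N''\le\gamma_4(N)$. Since $N$ is nilpotent, $\gamma_3(N)=1$, and so $G^{(d+2)}=1$. This completes the induction on $n$.

**Theorem A in general.** The group is soluble [16] of bounded Fitting height [3], and $\varphi$ is fixed-point-free on all invariant sections. It therefore suffices to treat a $p$-group $P$. Write $\varphi=\varphi_p\varphi_{p'}$. If $C_P(\varphi_{p'})$ were nontrivial, then $\varphi_p$ would fix a nontrivial element of it. So $\varphi_{p'}$ is fixed-point-free, and the coprime case applies. ∎

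## 9. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Put $d=\deg f$. By [9, Theorem 1.4], the Fitting height is at most $2+112d^2$. So it suffices to treat a characteristic section $P$ that is a $p$-group.

Since $f$ is nonzero modulo $p$, the automorphism $\varphi$ has at most $d$ distinct eigenvalues on the invariant elementary abelian sections of $P$. None equals $1$, and each has degree at most $d$ over $\mathbb F_p$. Replace $\varphi$ by its $p'$-part, which has the same eigenvalues. Its order on $P$ divides $p^{d!}-1$. By Theorem A, we may therefore assume that $p$ is large in terms of $d$.

Put $\alpha=\varphi^{d!}$, $A=\langle\alpha\rangle$ and $b=2^d$. Theorem A bounds the derived length of $P/[P,A]$. We show that $[P,A]^{(b)}=1$. By (1), it suffices to prove that $H^{(b)}=1$ for every $r$-parameter subgroup $H$, where $r=2^{b+1}$.

The group $H$ is generated by the $\varphi$-orbits of the $r$ elements $[g_i,\alpha]$. As $\varphi$ is semisimple with at most $d$ eigenvalues, $\dim H/\Phi(H)\le dr$. Since $H=[H,A]$, each eigenvalue $\lambda$ on $H/\Phi(H)$ has order greater than $d$. For any $\mu\neq0$, the $d+1$ scalars $\mu,\mu\lambda,\dots,\mu\lambda^d$ are then distinct. Hence $L(H)\otimes\overline{\mathbb F}_p$ is generated by at most $dr$ eigenvectors $x_i$ satisfying $(\operatorname{ad}x_i)^d=0$. By (S), its derived length is at most $b$.

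Let $\mathfrak L$ be the universal Lie ring of derived length at most $b$ on $dr$ generators satisfying $(\operatorname{ad}x_i)^d=0$. We claim that $\mathfrak L\otimes\mathbb Q$ is nilpotent. By induction on the derived length, its quotient $\mathfrak g$ by the last nonzero derived term $\mathfrak a$ is nilpotent and finite-dimensional. The action on $\mathfrak a$ factors through the Noetherian algebra $U(\mathfrak g)/(x_1^d,\dots,x_{dr}^d)$. Prime ideals of $U(\mathfrak g)$ are completely prime [4, Theorem 3.7.2], so every prime of this quotient contains all the $x_i$. Its augmentation ideal is therefore nilpotent, which proves the claim.

Thus $\gamma_c(\mathfrak L)/\gamma_{c+1}(\mathfrak L)$ is finite for some $c=c(d)$. If $p$ exceeds both $c$ and the order of this group, then $H$ has class less than $c$, and the Lazard correspondence applies to $H$. Extend the scalars of its Lie ring to an unramified extension of $\mathbb Z_p$ containing the $|\varphi|$th roots of unity. There are at most $d$ nonzero eigenspaces, and none has eigenvalue $1$. By (S), $H^{(b)}=1$. ∎

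*Proof of Corollary C.* (1) It suffices to treat finitely generated invariant subgroups. In the locally finite case, Theorem A applies directly.

Let $G$ be finitely generated and nilpotent. Theorem A applies to its finite torsion subgroup $T$. For suitable $e$, the subgroup $G^e$ is torsion-free and of finite index, so it has the same Mal'cev completion as $G/T$. The automorphism is fixed-point-free on that completion, since a power of any fixed element lies in $G^e$. Now (K) and the Mal'cev correspondence bound the derived length of $G/T$.

(2) Put $w=f_0(n)+1$. By coprimality, the orders of the fixed-point subgroups of the factors $G^{(iw)}/G^{((i+1)w)}$ have product $m$. So one of the first $\lfloor\log_2m\rfloor+1$ factors has no nontrivial fixed points. By Theorem A, that factor has derived length less than $w$. As $G$ is soluble, its derived series reaches $1$ within that factor. ∎
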